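\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\bv}{\mathbf v}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}

\title{Time-periodic Rayleigh--B\'enard convection\\ at every Prandtl number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Boussinesq equations for a plane fluid layer heated uniformly from below have time-periodic solutions, for every finite Prandtl number and every sufficiently large Rayleigh number. The walls may be rigid or stress-free. The solutions are three-dimensional, are not traveling waves, and bifurcate from steady convection in narrow cells. The oscillation comes from a delayed feedback between a mean wind and two competing families of rolls.
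\end{abstract}

\noindent{\it Keywords.} Boussinesq equations, Hopf bifurcation, shearing instability, singular limit

\noindent{\it Mathematics Subject Classification.} 76E06, 35B32, 35B10, 35Q35

\section{Introduction}

The Boussinesq equations are the standard model for convection in a fluid layer heated from below. Let the layer be $\mathbb R^2\times I$ with $I=(-\frac12,\frac12)$, and use coordinates $(x_1,x_2,z)$. The velocity $u$ and the deviation $\theta$ of the temperature from the conduction profile satisfy
\begin{equation}\label{e:B}
\begin{aligned}
P^{-1}(\partial_tu+u\cdot\nabla u)+\nabla p&=\Delta u+R\theta e_3,\qquad \operatorname{div}u=0,\\
\partial_t\theta+u\cdot\nabla\theta&=\Delta\theta+u_3 .
\end{aligned}
\end{equation}
Here $P>0$ is the Prandtl number and $R>0$ is the Rayleigh number. At $z=\pm\frac12$ one requires $\theta=0$, together with either
\begin{equation}\label{e:BC}
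u=0\quad\text{(rigid walls)}\qquad\text{or}\qquad u_3=\partial_zu_1=\partial_zu_2=0\quad\text{(free walls)}.
\end{equation}

Rigorous constructions of convecting solutions have concentrated on steady ones. Cellular flows were obtained by Yudovich \cite{Yu} and Rabinowitz \cite{Ra}, quasipatterns by Braaksma and Iooss \cite{BI}, and domain walls by Haragus and Iooss \cite{HI}. Steady flows further from onset have been verified with computer assistance \cite{WYNN}. There is a structural reason for this emphasis. The linearization at the conduction state is self-adjoint \cite{PS}, so that state never undergoes a Hopf bifurcation.

On the other hand, time-dependent convection is familiar from experiments and simulations. Busse \cite{Bu} found an oscillatory instability of rolls by formal expansions, for free walls and small $P$. Clever and Busse \cite{CB} computed it numerically for rigid walls. Mielke \cite{Mi} gave a rigorous spectral analysis of sideband instabilities of small rolls. Periodic or more complicated solutions have been constructed for modified equations, for instance with rotation \cite{HMW} or with specially designed spatial inhomogeneities \cite{Va}. For \eqref{e:B} itself with rigid walls, we know of no proof that a nonconstant time-periodic solution exists, for any $P$ and $R$. With free walls a steady pattern can be set in uniform translation, but we know of no proof that there are other periodic solutions.

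The purpose of this paper is to prove that periodic solutions which are not traveling waves exist for both kinds of walls, for every $P\in(0,\infty)$, and for all large $R$. No numerical computation enters the proof.

\section{Background and motivation}

{\em Shearing instability.} A horizontal mean wind tilts convection rolls, and tilted rolls carry momentum in the direction that reinforces the wind. Howard and Krishnamurti \cite{HK} described this instability with a Galerkin model of six modes. It was studied further by Hughes and Proctor \cite{HP} and by Rucklidge and Matthews \cite{RM}, through low-order models and simulations. These works found steady tilted rolls as well as oscillating ones, with narrow rolls and small $P$ favoring the instability.

{\em Competing rolls.} A wind weakens the rolls that lie across it, but hardly affects rolls aligned with it. The resulting competition in three dimensions was examined by Matthews, Rucklidge, Weiss and Proctor \cite{MRWP}. These two physical ideas underlie our construction.

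{\em Narrow cells.} When the horizontal wavenumber is close to $R^{1/4}$ and $R$ is large, convection consists of a single horizontal harmonic interacting with horizontal means. Blennerhassett and Bassom \cite{BB} used this to describe steady rolls by formal asymptotics. We work in the same regime, with a mean wind and two perpendicular families of rolls. Heat transport then fixes the total intensity of the rolls, but not how it is shared between the families. That share is a slow variable at every Prandtl number, which is why we need no smallness assumption on $P$.

\section{Scaling, symmetry, and main results}

\subsection{Scaling and symmetry}

Given parameters $r_1,r_2$, put
\begin{equation}\label{e:k}
\eps=R^{-1/4},\qquad k_j^2=\eps^{-2}-\tfrac12r_j\quad(j=1,2).
\end{equation}
We seek solutions, pressure included, with period $2\pi/k_j$ in $x_j$. Set
\[
x=k_1x_1,\quad y=k_2x_2,\quad \bv=(v_1,v_2,w)=(k_1u_1,k_2u_2,u_3),\quad b=\eps^{-2}\theta .
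\]
The domain becomes $\Omega=\mathbb T^2\times I$ with $\mathbb T=\mathbb R/2\pi\mathbb Z$, and we give it total measure one. From now on $\nabla=(\partial_x,\partial_y,\partial_z)$, $\nabla_h=(\partial_x,\partial_y)$, $\nabla_k=(k_1\partial_x,k_2\partial_y,\partial_z)$ and $\Delta_k=\nabla_k\cdot\nabla_k$. Then \eqref{e:B} reads
\begin{equation}\label{e:S}
\begin{aligned}
P^{-1}(\partial_t+\bv\cdot\nabla)v_j+k_j^2\partial_jp&=\Delta_kv_j\quad(j=1,2),\\
P^{-1}(\partial_t+\bv\cdot\nabla)w+\partial_zp&=\Delta_kw+\eps^{-2}b,\qquad\operatorname{div}\bv=0,\\
(\partial_t+\bv\cdot\nabla)b&=\Delta_kb+\eps^{-2}w .
\end{aligned}
\end{equation}
This system is invariant under the two maps that send $W=(v_1,v_2,w,b)$ to
\begin{equation}\label{e:sym}
(v_1,-v_2,w,b)(x,-y,z)\qquad\text{and}\qquad(-v_1,v_2,-w,-b)(\pi-x,y+\pi,-z).
\end{equation}
Let $X$ be the space of $W\in H^1(\Omega)^4$ that are fixed by both maps, satisfy $\operatorname{div}\bv=0$, and have $w=b=0$ on the walls. For rigid walls we also require $v_1=v_2=0$ there. All linearizations of \eqref{e:S} are taken within this symmetry class. The horizontal average of $v_1$ is called the {\em mean wind}.

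\subsection{Main results}

Fix $P\in(0,\infty)$ and either of the boundary conditions \eqref{e:BC}. For a given Rayleigh number we vary the horizontal periods along a curve, with parameter $N$.

\begin{theorem}\label{t:eig}
There exist $R_0,c_0>0$, an interval $[N_-,N_+]$, and analytic functions $r_1(N)$, $r_2(N)$ on it, with the following property. For each $R>R_0$, system \eqref{e:S} has an analytic family of smooth equilibria $W_*(N)\in X$ whose linearizations satisfy:
\begin{enumerate}
\item There is an algebraically simple eigenvalue $\lambda(N)$, analytic in $N$, with $c_0\le\im\lambda(N)\le1/c_0$. Its eigenfunction has nonzero mean wind.
\item Every eigenvalue other than $\lambda(N)$ and $\overline{\lambda(N)}$ has negative real part.
\item $\re\lambda(N_-)<0<\re\lambda(N_+)$.
\end{enumerate}
\end{theorem}

The crossing in part 3 is not claimed to be transversal. A change of sign is enough to force a Hopf bifurcation, and this yields our main result.

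\begin{theorem}\label{t:hopf}
For every $R>R_0$, problem \eqref{e:B}--\eqref{e:BC} has a smooth solution $(u,p,\theta)$ that is periodic in $x_1$, $x_2$ and $t$, and whose horizontally averaged velocity is not constant in time. In particular, it is neither steady nor a traveling wave. As $R\to\infty$, its horizontal periods are $2\pi R^{-1/4}(1+O(R^{-1/2}))$, and its least time period stays between two positive constants.
\end{theorem}

We do not determine whether these periodic solutions are stable, and the proof gives no numerical value for $R_0=R_0(P)$. Two-dimensional flows and the case $P=\infty$ are not covered.

\section{A formal narrow-cell approximation}\label{s:formal}

This section is heuristic. It introduces the limit system and outlines the proof.

Every $W\in X$ splits uniquely as $W^m+W^c+W^r$, with all three parts in $X$. The horizontal mean is $W^m=(V(z),0,0,T(z))$. The {\em critical part} $W^c$ has the form
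\begin{equation}\label{e:crit}
\begin{aligned}
w^c&=\sqrt2\,\re(Ae^{ix})+\sqrt2\,C\cos y, & v_1^c&=\sqrt2\,\re(iA'e^{ix}),\\
b^c&=\sqrt2\,\re(A^\flat e^{ix})+\sqrt2\,C^\flat\cos y, & v_2^c&=-\sqrt2\,C'\sin y ,
\end{aligned}
\end{equation}
where the coefficients depend on $z$ and primes denote $z$-derivatives. The {\em remainder} $W^r$ consists of the $\cos y$ component of $v_1$ and all Fourier modes $e^{i(n_1x+n_2y)}$ with $n_1^2+n_2^2\ge2$. By \eqref{e:sym},
\begin{equation}\label{e:par}
A(-z)=\overline{A(z)},\qquad C\text{ is real and even},\qquad T,V\text{ are real and odd},
\end{equation}
and $A^\flat,C^\flat$ have the symmetries of $A,C$.

Suppose we neglect $W^r$ and terms of order $\eps^2$. The $e^{ix}$ coefficient of the pressure is then $-A'$, and
\begin{align*}
P^{-1}(\partial_t+iV)A&=2A''+\tfrac12r_1A+\eps^{-2}(A^\flat-A),\\
(\partial_t+iV)A^\flat+T'A&=(A^\flat)''+\tfrac12r_1A^\flat+\eps^{-2}(A-A^\flat).
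\end{align*}
So $A^\flat\approx A$, and adding the equations removes the large terms. Treating $C$ likewise and writing $\beta=1+P^{-1}$, we arrive at the {\em limit system}
\begin{equation}\label{e:L}
\begin{aligned}
\beta(\partial_tA+iVA)&=3A''+(r_1-T')A, &\qquad \partial_tT&=T''-(|A|^2+C^2)',\\
\beta\,\partial_tC&=3C''+(r_2-T')C, & \partial_tV&=PV''+(\im\bar AA')' .
\end{aligned}
\end{equation}
At the walls $A=C=T=0$, and $V=0$ (rigid) or $V'=0$ (free). We write $X_0$ for the real space of $U=(A,C,T,V)$ in $H^1(I)$ that satisfy \eqref{e:par} and the Dirichlet conditions just listed.

We will find equilibria of \eqref{e:L} with a wind of small amplitude $s$. They have two small eigenvalues, which obey an approximate equation
\[
\ell\lambda^3+E\lambda^2+s^2\Gamma\lambda+s^2E\omega^2\approx0,\qquad E,\omega>0 .
\]
The terms containing $E$ describe a predator--prey oscillation, in which the $A$-rolls drive the wind and the wind suppresses them in favor of the $C$-rolls. The coefficient $\ell$ measures the delay in the response of the tilt, and $\Gamma$ measures damping. The oscillation grows if $\ell\omega^2>\Gamma$. We show that this inequality fails for the weakest rolls that can drive a wind, and holds for suitable strong ones.

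Section~\ref{s:ref} compares \eqref{e:S} with \eqref{e:L} rigorously. Sections~\ref{s:eq} and \ref{s:eig0} analyze \eqref{e:L}, and Section~\ref{s:full} transfers the conclusions to \eqref{e:S}.

\section{Reformulation of the equations}\label{s:ref}

In this section $(r_1,r_2)$ ranges over a bounded set and $\eps$ is small. Constants implied by $\lesssim$ and $O(\cdot)$ are uniform in these parameters. An unmarked norm is that of $L^2$.

\subsection{Weighted weak formulation}

Define
\begin{align*}
(W,\tilde W)&=\int_\Omega P^{-1}\Big(\sum_jk_j^{-2}v_j\tilde v_j+w\tilde w\Big)+b\tilde b,\\
q(W,\tilde W)&=\int_\Omega\sum_jk_j^{-2}\nabla_kv_j\cdot\nabla_k\tilde v_j+\nabla_kw\cdot\nabla_k\tilde w+\nabla_kb\cdot\nabla_k\tilde b-\eps^{-2}(w\tilde b+b\tilde w).
\end{align*}
The mean wind, mean temperature, critical part and remainder are mutually orthogonal for both forms. Let $\cS$ multiply the mean wind by $k_1^2$ and the remainder by $\eps^{-1/2}$, leaving the other two parts unchanged. Put
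\[
\fm_\eps(W,\tilde W)=(W,\cS\tilde W),\quad \fq_\eps(W,\tilde W)=q(W,\cS\tilde W),\quad \fn_\eps(W,\hat W,\tilde W)=(\bv\cdot\nabla\hat W,\cS\tilde W).
\]
Since $\cS$ is an isomorphism of $X$, the weak form of \eqref{e:S} is
\begin{equation}\label{e:weak}
\fm_\eps(\partial_tW,\tilde W)+\fq_\eps(W,\tilde W)+\fn_\eps(W,W,\tilde W)=0\qquad\text{for all }\tilde W\in X.
\end{equation}
System \eqref{e:L} has the same weak form on $X_0$, with
\begin{align*}
\fm_0(U,U)&=\beta\|A\|^2+\beta\|C\|^2+\|T\|^2+P^{-1}\|V\|^2,\\
\fq_0(U,U)&=3\|A'\|^2+3\|C'\|^2-r_1\|A\|^2-r_2\|C\|^2+\|T'\|^2+\|V'\|^2,\\
\fn_0(U,\hat U,\tilde U)&=\int_I\beta V\re(i\hat A\bar{\tilde A})+\hat T'\big(\re(A\bar{\tilde A})+C\tilde C\big)\\
&\qquad\quad-\tilde T'\big(\re(A\bar{\hat A})+C\hat C\big)+P^{-1}\tilde V'\im(\bar A\hat A').
\end{align*}
In spectral problems, $\re A$ and $\im A$ are treated as separate real unknowns and then complexified.

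The means contribute $\|T'\|^2+\|V'\|^2$ to $\fq_\eps(W,W)$. By \eqref{e:k}, the pair $(A,A^\flat)$ contributes exactly
\begin{equation}\label{e:qA}
k_1^{-2}\|A''\|^2+2\|A'\|^2+\|(A^\flat)'\|^2+\eps^{-2}\|A-A^\flat\|^2-\tfrac12r_1(\|A\|^2+\|A^\flat\|^2),
\end{equation}
and its contribution to $\fm_\eps(W,W)$ is $P^{-1}(k_1^{-2}\|A'\|^2+\|A\|^2)+\|A^\flat\|^2$. The formulas for $(C,C^\flat)$ are the same with $k_2,r_2$. The modes of $w^r$ and $b^r$ satisfy $k_1^2n_1^2+k_2^2n_2^2\ge\frac32\eps^{-2}$, so $q(W^r,W^r)$ is at least one third of the sum of its gradient terms.

Fix $\sigma$ with $\sigma\min(1,P^{-1})\ge1+\sup|r_j|$. Then $\fa_\eps=\fq_\eps+\sigma\fm_\eps$ and $\fa_0=\fq_0+\sigma\fm_0$ are inner products on $X$ and $X_0$. We use them for all operator norms and adjoints, and write $\|\cdot\|_\eps$ for the norm on $X$.

Call a scalar function $f$ on $\Omega$ {\em small} if
\[
\|f\|+\|\nabla_hf\|\lesssim\eps,\qquad\|\partial_zf\|\lesssim1 .
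\]
Call it {\em tame} if it is a combination of $1,\cos x,\sin x,\cos y$ with coefficients bounded in $H^1(I)$. The formulas above show that $\|W\|_\eps\le1$ implies
\begin{equation}\label{e:bd}
\begin{gathered}
V,\ T,\ w^c,\ b^c\text{ are tame},\qquad\|A-A^\flat\|+\|C-C^\flat\|\lesssim\eps,\\
\eps v_j^c,\quad\eps^{3/4}v_j^r,\quad\eps^{-1/4}w^r,\quad\eps^{-1/4}b^r\quad\text{are small}.
\end{gathered}
\end{equation}
In particular the map $J:X\to X_0$, $JW=(A,C,T,V)$, is bounded uniformly in $\eps$.

\subsection{Comparison with the limit system}

\begin{lemma}\label{l:forms}
If $W,\hat W,\tilde W$ have norm at most one in $X$, then
\begin{align*}
\fm_\eps(W,\tilde W)&=\fm_0(JW,J\tilde W)+O(\eps),\\
\fn_\eps(W,\hat W,\tilde W)&=\fn_0(JW,J\hat W,J\tilde W)+O(\eps^{1/4}).
\end{align*}
\end{lemma}

\begin{proof}
The first estimate is immediate from \eqref{e:bd}. For the second, let $B(f,g)=\int_\Omega(\bv\cdot\nabla f)g$, and note that $B(f,g)=-B(g,f)$. Write $v_h=(v_1,v_2)$. By \eqref{e:bd}, $\|w\|_{H^1}+\|v_h\|\lesssim1$ and $\|v_h\|_{H^1}\lesssim\eps^{-1}$. Interpolation gives $\|v_h\|_{L^3}\lesssim\eps^{-1/2}$.

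{\bf Step 1.} We claim that
\begin{equation}\label{e:Bsm}
|B(f,g)|\lesssim\eps^{1/2}\qquad\text{if $g$ is small and $f$ is tame or small.}
\end{equation}
Indeed, $\|g\|_{L^6}\lesssim1$ and $\|g\|_{L^3}\lesssim\eps^{1/2}$. The vertical term is at most $\|w\|_{L^6}\|\partial_zf\|\|g\|_{L^3}$. The horizontal term is at most $\|v_h\|\|\nabla_hf\|_{L^\infty}\|g\|$ for tame $f$, and at most $\|v_h\|_{L^3}\|\nabla_hf\|\|g\|_{L^6}$ for small $f$. This proves \eqref{e:Bsm}.

Each of $\hat v_j/k_j$, $\hat w$, $\hat b$ is the sum of a tame and a small function. Hence $\tilde W^r$ contributes $O(\eps^{-1/2}\eps^{1/4}\eps^{1/2})=O(\eps^{1/4})$ to $\fn_\eps$, and $\tilde v_j^c$ contributes $O(\eps^{1/2})$.

{\bf Step 2.} The mean wind $\tilde V$ contributes
\[
P^{-1}B(\hat v_1,\tilde V)=-P^{-1}\int_\Omega w\,\hat v_1\tilde V'.
\]
We have $\sup_z\|w^r\|_{L^2(\mathbb T^2)}+\|\hat v_1^r\|\lesssim\eps^{1/4}$, and $w$ has zero horizontal mean. So we may replace $w\hat v_1$ by $w^c\hat v_1^c$, with error $O(\eps^{1/4})$. The horizontal mean of that product is $-\im(\bar A\hat A')$. This gives the last term of $\fn_0$.

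{\bf Step 3.} There remains $P^{-1}B(\hat w,\tilde w^c)+B(\hat b,\tilde b^c+\tilde T)$. By \eqref{e:Bsm} and antisymmetry we may drop $\hat w^r$ and $\hat b^r$. Both arguments of $B$ are then tame, so we may also drop $\bv^r$, because $\|\bv^r\|\lesssim\eps^{1/4}$. Critical parts change sign under $(x,y)\mapsto(x+\pi,y+\pi)$, so terms with an odd number of critical factors integrate to zero. What is left is
\[
\int_\Omega V\big(P^{-1}\tilde w^c\partial_x\hat w^c+\tilde b^c\partial_x\hat b^c\big)+\hat T'w^c\tilde b^c-\tilde T'w^c\hat b^c .
\]
Replacing $\hat b^c,\tilde b^c$ by $\hat w^c,\tilde w^c$ costs $O(\eps)$ and gives the other terms of $\fn_0$.
\end{proof}

\begin{lemma}\label{l:JJ}
For each $U\in X_0$ we have $JJ^*U\to U$ in $X_0$ as $\eps\to0$, uniformly in $(r_1,r_2)$. If $U=(0,0,0,V)$, then $JJ^*U=U$.
\end{lemma}

\begin{proof}
The element $W=J^*U$ is defined by $\fa_\eps(W,\tilde W)=\fa_0(U,J\tilde W)$ for all $\tilde W$. The two inner products agree on mean winds, which proves the last statement.

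For the first, take a sequence $\eps\to0$ along which $(r_1,r_2)$ converges. The norms $\|W\|_\eps$ are bounded, so $JW\rightharpoonup U_\infty$ along a subsequence. By \eqref{e:bd}, $A^\flat,C^\flat$ have the same weak limits as $A,C$. Test with $\tilde W^r=0$ and with $\tilde A=\tilde A^\flat$, $\tilde C=\tilde C^\flat$ in $C_c^\infty(I)$. In the bilinear version of \eqref{e:qA}, the $\eps^{-2}$ term vanishes and the first term is $O(\eps)$. Thus $\fa_0(U_\infty,\tilde U)=\fa_0(U,\tilde U)$ for a dense set of $\tilde U$, and $U_\infty=U$.

Moreover $\fa_\eps(W,W)=\fa_0(U,JW)\to\fa_0(U,U)$. The undifferentiated terms with bounded coefficients converge by compactness, and all other terms of $\fa_\eps(W,W)$ are nonnegative. Weak lower semicontinuity then forces $\|A'\|,\|C'\|,\|T'\|,\|V'\|$ to converge to their values at $U$. So the convergence is strong.
\end{proof}

\subsection{A bound on unstable eigenvalues}

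\begin{lemma}\label{l:bound}
Let $U_*$ range over a set of equilibria of \eqref{e:L} that is bounded in $C^1(\bar I)$. Then the eigenvalues with $\re\lambda\ge0$ of the linearizations at $U_*$ are uniformly bounded. The same is true for equilibria $W_*$ of \eqref{e:S} with $\|W_*\|_\eps\lesssim1$, provided $\eps$ and $\|JW_*-U_*\|_{H^1}$ are small enough.
\end{lemma}

\begin{proof}
We treat \eqref{e:S}. The proof for \eqref{e:L} is the same without the error terms. An eigenfunction satisfies
\[
(\lambda-\sigma)\fm_\eps(W,\tilde W)+\fa_\eps(W,\tilde W)=-\fn_\eps(W_*,W,\tilde W)-\fn_\eps(W,W_*,\tilde W).
\]
Let $\tilde W$ be the complex conjugate of $W$, with its mean wind multiplied by a number $d\in(0,1)$. Write $\fm,\fa>0$ for the resulting values of $\fm_\eps,\fa_\eps$.

By Lemma~\ref{l:forms}, we may replace $\fn_\eps$ and $W_*$ by $\fn_0$ and $U_*$, with error $o(1)\fa/d$. Just one of the resulting terms contains derivatives of both $JW$ and $J\tilde W$, namely the one with $\tilde V'\im(\bar A_*A')$. It is $O(d\|V'\|\|A'\|)=O(\sqrt d\,\fa)$. The others are $O(d^{-1}\sqrt{\fm\fa})$. Fixing $d$ small, we obtain
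\[
|(\lambda-\sigma)\fm+\fa|\le\tfrac12\fa+O(\fm).
\]
If $\re\lambda\ge0$, taking real parts gives $\fa\lesssim\fm$, and then $|\lambda|\lesssim1$.
\end{proof}

\section{Analysis of equilibria of the limit system}\label{s:eq}

Integrals in this section and the next are over $I$.

\subsection{Equilibria without wind}

For $N>3\pi^2$, the problem
\begin{equation}\label{e:rho}
3\rho''+(N-\rho^2)\rho=0,\qquad\rho(\pm\tfrac12)=0,
\end{equation}
has a positive solution. With $K=K(\kappa)$ the complete elliptic integral, it is given by
\[
\rho(z)=2\sqrt6\,\kappa K\operatorname{sn}\big(K(2z+1),\kappa\big),\qquad N=12K^2(1+\kappa^2),\qquad0<\kappa<1 .
\]
Thus $\rho$ is analytic in $N$, even in $z$, decreasing on $(0,\frac12)$, and has simple zeros at the walls. Also $\rho^2<N$. We have $\rho\to0$ uniformly as $N\downarrow3\pi^2$, and $\rho^2/N\to1$ locally uniformly in $I$ as $N\to\infty$.

Put $r(N)=N-\int\rho^2$. If $r_1=r_2=r(N)$, then for every $\gamma\in[0,1]$ system \eqref{e:L} has the equilibrium
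\begin{equation}\label{e:mix}
A=\sqrt\gamma\,\rho,\qquad C=\sqrt{1-\gamma}\,\rho,\qquad T'=\rho^2-\int\rho^2,\qquad V=0 .
\end{equation}
Define
\[
L=3\partial_z^2+N-\rho^2,\qquad\cD f=\rho^{-2}(\rho^2f')',\qquad\langle f\rangle=\frac{\int\rho^2f}{\int\rho^2}.
\]
Then $L(\rho f)=3\rho\,\cD f$. With Dirichlet conditions, $L\le0$ and its kernel is spanned by $\rho$. Hence $2\rho^2-L$ has a positive Green's function.

\begin{lemma}\label{l:r}
We have $\partial_N\rho>0$ in $I$ and $0<dr/dN<1$. Moreover $\limsup_{N\to\infty}N^2\,dr/dN=\infty$.
\end{lemma}

\begin{proof}
Differentiating \eqref{e:rho} gives
\begin{equation}\label{e:dN}
(2\rho^2-L)\partial_N\rho=\rho,
\end{equation}
so $\partial_N\rho>0$. Let $e=\int\rho\,\partial_N\rho>0$. Pairing \eqref{e:dN} with $\partial_N\rho$ yields $e\ge2\int(\rho\,\partial_N\rho)^2>2e^2$. Thus $dr/dN=1-2e\in(0,1)$. Finally,
\[
r=\int(N-\rho^2)\ge\frac1N\int(N-\rho^2)\rho^2=\frac3N\int\rho'^2\to\infty,
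\]
because $\rho/\sqrt N$ vanishes at the walls and tends to $1$ inside. So $dr/dN$ is not integrable at infinity.
\end{proof}

\subsection{The threshold for a wind}

Let $\Lambda=\Lambda(N)>0$ be the least eigenvalue of $-V''=\Lambda\rho^2V$ among odd functions, with the wall condition for $V$. It is simple and analytic in $N$. Let $V_0$ be the eigenfunction that is positive on $(0,\frac12)$ and has $\int V_0^2=\frac12$. By the Rayleigh quotient and Lemma~\ref{l:r}, $\Lambda$ is strictly decreasing and tends to infinity as $N\downarrow3\pi^2$. As $N\to\infty$,
\begin{equation}\label{e:nu}
N\Lambda\to\nu^2,\qquad V_0\to\sin\nu z\ \text{ in }C^1(\bar I),
\end{equation}
where $\nu=2\pi$ for rigid walls and $\nu=\pi$ for free walls. From now on we set
\[
\gamma=\frac{3P\Lambda}{\beta},\qquad\mu=P\Lambda\rho^2=\frac\beta3\gamma\rho^2 .
\]
There is a unique $N_c$ at which $\gamma=1$, and $0<\gamma<1$ for $N>N_c$. Define a smooth odd function $\phi_0$ by
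\begin{equation}\label{e:phi}
\phi_0'(z)=-\frac{\beta}{3\rho(z)^2}\int_z^{1/2}\rho^2V_0,\qquad\text{so that}\qquad(\gamma\rho^2\phi_0')'=\mu V_0=-PV_0''.
\end{equation}
We will use the positive numbers
\begin{equation}\label{e:DE}
D=\int\mu V_0^2,\quad\Phi=\langle\phi_0'^2\rangle,\quad E_1=\int\gamma\rho^2\phi_0'^2=-\int\mu\phi_0V_0,\quad E=\int V_0^2+E_1 .
\end{equation}

Let $N>N_c$. At an equilibrium near \eqref{e:mix}, the quotients $A/\rho$ and $C/\rho$ are smooth and nonzero on $\bar I$. So we can write $A=\sqrt m\,e^{i\phi}$ with $\phi$ smooth and odd. The steady equations give
\begin{equation}\label{e:st}
(m\phi')'=\frac\beta3mV=-PV''.
\end{equation}
Write the perturbations of $\log|A|$, $\log C$, $T$, $\phi$, $V$ as $f,g,\vartheta,\psi,v$. For an eigenfunction these are smooth on $\bar I$, with $f,g$ even and $\vartheta,\psi,v$ odd. Only $\vartheta$ and $v$ carry boundary conditions. The eigenvalue problem becomes
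\begin{align}
\beta\lambda f&=3m^{-1}(mf')'-6\phi'\psi'-\vartheta',\label{e:f}\\
\beta\lambda g&=3C^{-2}(C^2g')'-\vartheta',\label{e:g}\\
\lambda\vartheta&=\vartheta''-2(mf+C^2g)',\label{e:th}\\
\beta(\lambda\psi+v)&=3m^{-1}(m\psi')'+6\phi'f',\label{e:psi}\\
\lambda v&=Pv''+(m\psi')'+2(m\phi'f)'.\label{e:v}
\end{align}
We also put $F=\gamma f+(1-\gamma)g$.

\begin{lemma}\label{l:zero}
For $N>N_c$, the linearization at \eqref{e:mix} has a semisimple double eigenvalue $0$, with eigenfunctions
\begin{equation}\label{e:ker}
f=(1-\gamma)\xi,\quad g=-\gamma\xi,\quad\vartheta=0,\quad(\psi,v)=\eta(\phi_0,V_0),\qquad\xi,\eta\in\mathbb C.
\end{equation}
All other eigenvalues have negative real part.
\end{lemma}

\begin{proof}
Here $\phi=0$, and the problem splits into three blocks. Let $\re\lambda\ge0$.

The first block is $\beta\lambda F=3\cD F-\vartheta'$, $\lambda\vartheta=\vartheta''-2(\rho^2F)'$. It gives
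\[
\re\lambda\int(2\beta\rho^2|F|^2+|\vartheta|^2)=-\int(6\rho^2|F'|^2+|\vartheta'|^2).
\]
So $\vartheta=0$, then $(\rho^2F)'=0$, and hence $F=0$.

The second block is $\beta\lambda(f-g)=3\cD(f-g)$. It is self-adjoint and nonpositive, and its kernel consists of the constants.

In the third block put $\zeta=\lambda\psi+v$. Then $(\gamma\rho^2\psi')'=\mu\zeta$ and $\lambda v=Pv''+\mu\zeta$, which yield
\[
\lambda\int(\gamma\rho^2|\psi'|^2+|v|^2)=-\int(P|v'|^2-\mu|v|^2)-\int\mu|\zeta-v|^2 .
\]
The right side is nonpositive by the definition of $\Lambda$. Thus $\lambda=0$ and $(\psi,v)$ is a multiple of $(\phi_0,V_0)$. A generalized eigenfunction would satisfy $Pv''+\mu v=V_0-\mu\phi_0$. Pairing with $V_0$ would give $E=0$, which is false.
\end{proof}

\subsection{Equilibria with a weak wind}

\begin{proposition}\label{p:tilt}
For $N$ in a compact subinterval of $(N_c,\infty)$ and $|s|$ small, there are equilibria $U_*(s,N)$ of \eqref{e:L} with $r_2=r(N)$ and $r_1=r(N)+\delta(s,N)$. Both $\delta$ and $U_*$ are analytic in $(s,N)$, the latter with values in any $C^n(\bar I)$. In each such norm,
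\begin{equation}\label{e:tilt}
\frac m{\rho^2}=\gamma+O(s^2),\quad\frac{C^2}{\rho^2}=1-\gamma+O(s^2),\quad(\phi,V)=s(\phi_0,V_0)+O(s^3).
\end{equation}
At $s=0$ we have $\delta=0$, and $U_*$ is the equilibrium \eqref{e:mix}.
\end{proposition}

\begin{proof}
Substitute $A=\alpha+is\chi$ and $V=sY$. The steady equations follow from
\begin{gather*}
3\alpha''+(r+\delta-T')\alpha+s^2\beta Y\chi=0,\qquad3C''+(r-T')C=0,\\
T''=(\alpha^2+s^2\chi^2+C^2)',\\
3\chi''+(r+\delta-T')\chi=\beta Y\alpha,\qquad PY''+(\alpha\chi'-\chi\alpha')'=0 .
\end{gather*}
We add the normalization $\int YV_0=\frac12$ and regard $\delta$ as unknown. At $s=0$ there is a solution with $\delta=0$, with $\alpha,C,T$ as in \eqref{e:mix}, and with $Y=V_0$ and $\chi=\chi_0:=\sqrt\gamma\,\rho\phi_0$.

The derivative with respect to the unknowns has triangular principal part with constant positive diagonal. It is therefore Fredholm of index zero, and we show that it is injective. Denote an element of its kernel by $(\alpha f,Cg,\vartheta,\dot\chi,v,\dot\delta)$. The first two equations give $3\cD(f-g)+\dot\delta=0$, and integrating against $\rho^2$ shows $\dot\delta=0$. As in Lemma~\ref{l:zero}, it follows that $F=\vartheta=0$ and that $f$ is constant. The last two equations now give
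\[
L\dot\chi=\beta\sqrt\gamma\,\rho\,(v+fV_0),\qquad Pv''+\tfrac13\sqrt\gamma\,\rho\,L(\dot\chi+f\chi_0)=0 .
\]
Hence $Pv''+\mu v+2f\mu V_0=0$. Pairing with $V_0$ gives $f=0$, and so $g=0$. The normalization then gives $v=0$, and $\dot\chi=0$ because it is odd and $L\dot\chi=0$.

The analytic implicit function theorem applies. Since $s$ enters only through $s^2$, we obtain \eqref{e:tilt}.
\end{proof}

\section{Analysis of eigenvalues of the limit system}\label{s:eig0}

\subsection{Two identities}

Let $\langle\cdot\rangle_A$ and $\langle\cdot\rangle_C$ denote averages with the weights $m$ and $C^2$.

\begin{lemma}
Every solution of \eqref{e:f}--\eqref{e:v} satisfies
\begin{align}
\lambda\int(Vv+m\phi'\psi')&=\frac{2\beta}3\int mV^2f,\label{e:I}\\
\beta\lambda\big(\langle f\rangle_A-\langle g\rangle_C\big)&=-6\langle\phi'\psi'\rangle_A-\langle\vartheta'\rangle_A+\langle\vartheta'\rangle_C .\label{e:II}
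\end{align}
\end{lemma}

\begin{proof}
Averaging \eqref{e:f} and \eqref{e:g} gives \eqref{e:II}. Next, multiply \eqref{e:v} by $V$ and \eqref{e:psi} by $mV/3$, subtract, and integrate. By \eqref{e:st} we have $P\int Vv''=-\frac\beta3\int mVv$, so
\[
\lambda\int\Big(Vv-\frac\beta3mV\psi\Big)=-2\int m\phi'(Vf)' .
\]
Integrating by parts with $(m\phi')'=\frac\beta3mV$ gives \eqref{e:I}.
\end{proof}

\subsection{Expansion of the small eigenvalues}

We define three smooth functions $G,H,Z$, and from them three numbers. Let $G$ be the even function with $\langle G\rangle=0$ and
\begin{equation}\label{e:G}
G'(z)=\frac1{\rho(z)^2}\int_z^{1/2}\rho^2(\phi_0'^2-\Phi),\qquad\text{that is,}\qquad-\cD G=\phi_0'^2-\Phi .
\end{equation}
Let $H$ solve
\begin{equation}\label{e:H}
-3\cD H+2\rho^2H=\phi_0'^2+h,\qquad h=2\int\rho^2H .
\end{equation}
This says $(2\rho^2-L)(\rho H)=\rho(\phi_0'^2+h)$. By pairing with $\partial_N\rho$ and using \eqref{e:dN}, the condition on $h$ is seen to be equivalent to
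\begin{equation}\label{e:h}
h\,\frac{dr}{dN}=2\int\rho\,\partial_N\rho\;\phi_0'^2 .
\end{equation}
So $H$ exists and is unique, and $h>0$ and $H>0$ by Lemma~\ref{l:r}. Finally, let $Z$ be the odd solution, with the wall condition for $V$, of
\begin{equation}\label{e:Z}
PZ''+\mu Z=V_0-\mu\phi_0-\frac ED\mu V_0,\qquad\int\mu\phi_0(\phi_0+Z)=0 .
\end{equation}
By \eqref{e:DE}, the right side of the differential equation is orthogonal to $V_0$, and the side condition determines the free multiple of $V_0$. Put
\[
\Gamma_1=\int\mu V_0^2G,\qquad\Gamma_2=\int\mu V_0^2H>0,\qquad\ell=\int V_0Z .
\]
These are continuous functions of $N>3\pi^2$.

\begin{proposition}\label{p:exp}
Let $N$ lie in a compact subinterval of $(N_c,\infty)$. For small $s>0$, the linearization at $U_*(s,N)$ has a conjugate pair of algebraically simple eigenvalues $\lambda,\bar\lambda$, with
\[
\lambda=i\omega s+\lambda_2s^2+O(s^3)
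\]
uniformly in $N$. Here $\omega>0$ and $\lambda_2$ are given by
\begin{equation}\label{e:l2}
\omega^2=\frac{12(1-\gamma)D\Phi}{\beta E},\qquad2E\lambda_2=\ell\omega^2-4(1-\gamma)\Gamma_1-12\gamma\Gamma_2 .
\end{equation}
The eigenfunction has $v\ne0$. All other eigenvalues have negative real part.
\end{proposition}

\begin{proof}
{\bf Step 1.} The linearizations form an analytic family with compact resolvent. By Lemmas~\ref{l:bound} and \ref{l:zero} and perturbation theory \cite{Ka}, all eigenvalues have negative real part except possibly the two near zero. These two are the eigenvalues of a real $2\times2$ matrix that is analytic in $(s,N)$. It vanishes at $s=0$ by semisimplicity, so it has the form $s\mathcal M(s,N)$.

Take a sequence $s\to0$ along which $\lambda/s$ converges to an eigenvalue $\lambda_1$ of $\mathcal M(0,N)$. Along a subsequence, normalized eigenfunctions converge in every $C^n$ to \eqref{e:ker}, with $(\xi,\eta)\ne0$. Divide \eqref{e:I} by $s^2$ and \eqref{e:II} by $s$. In the limit,
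\begin{equation}\label{e:lead}
\lambda_1E\eta=2(1-\gamma)D\xi,\qquad\beta\lambda_1\xi=-6\Phi\eta .
\end{equation}
Therefore $\xi\eta\ne0$ and $\lambda_1^2=-\omega^2$. So $\mathcal M(0,N)$ has the simple eigenvalues $\pm i\omega$. It follows that $\lambda=\lambda_1s+\lambda_2s^2+\cdots$, with $\lambda_1=i\omega$, and its eigenfunction are analytic through $s=0$. Also $v\neq0$ for small $s$.

We normalize the eigenfunction by $\int m\phi'\psi'=sE_1$ for all $s$, so that $\eta=1$. We put $\xi(s)=\langle f\rangle_A-\langle g\rangle_C$. A superscript $(1)$ will denote the coefficient of $s$.

{\bf Step 2.} We compute the first-order corrections, using \eqref{e:tilt}. The difference of \eqref{e:f} and \eqref{e:g} gives
\[
\beta\lambda_1\xi(0)=3\cD(f-g)^{(1)}-6\phi_0'^2 .
\]
Since $\langle f-g\rangle=\xi(s)+O(s^2)$, it follows from \eqref{e:lead} and \eqref{e:G} that $f-g=\xi(s)-2sG+O(s^2)$. Equations \eqref{e:f}--\eqref{e:th} also give
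\[
3\cD F^{(1)}-6\gamma\phi_0'^2=(\vartheta^{(1)})'=2\rho^2F^{(1)}-2\int\rho^2F^{(1)},
\]
so $F^{(1)}=-6\gamma H$. As $f=F+(1-\gamma)(f-g)$, we find
\begin{equation}\label{e:fexp}
\int\mu V_0^2f=(1-\gamma)D\,\xi(s)-s\big(2(1-\gamma)\Gamma_1+6\gamma\Gamma_2\big)+O(s^2).
\end{equation}

Because $f'=O(s)$, equations \eqref{e:psi} and \eqref{e:v} give
\begin{align*}
(\gamma\rho^2\psi^{(1)\prime})'&=\mu(\lambda_1\phi_0+v^{(1)}),\\
\lambda_1V_0&=Pv^{(1)\prime\prime}+(\gamma\rho^2\psi^{(1)\prime})'+2(1-\gamma)\xi(0)\mu V_0 .
\end{align*}
The normalization implies $\int\gamma\rho^2\phi_0'\psi^{(1)\prime}=0$. Since $2(1-\gamma)\xi(0)=\lambda_1E/D$, comparison with \eqref{e:Z} shows that $v^{(1)}=\lambda_1Z$.

{\bf Step 3.} The two averages in \eqref{e:II} have normalized weights that differ by $O(s^2)$, and $\vartheta'=O(s)$. Hence \eqref{e:II} gives
\[
\beta\lambda\,\xi(s)=-6\Phi s+O(s^3).
\]
Identity \eqref{e:I}, divided by $s$, gives
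\[
\lambda(E+\ell\lambda)=2s\int\mu V_0^2f+O(s^3).
\]
Multiply this by $\lambda$ and insert \eqref{e:fexp}. The result is
\[
\ell\lambda^3+E\lambda^2+s^2\big(4(1-\gamma)\Gamma_1+12\gamma\Gamma_2\big)\lambda+s^2E\omega^2=O(s^4).
\]
The coefficient of $s^3$ yields \eqref{e:l2}.
\end{proof}

\subsection{The change of sign}

\begin{proposition}\label{p:sign}
There exist $N_c<N_-<N_+$ with $\lambda_2(N_-)<0<\lambda_2(N_+)$.
\end{proposition}

\begin{proof}
As $N\downarrow N_c$ we have $\gamma\to1$ and $\omega\to0$, so $\lambda_2\to-6\Gamma_2/E<0$. This provides $N_-$. Now let $N\to\infty$, and consider the three terms in \eqref{e:l2}.

(a) By \eqref{e:nu}, $\mu\to\mu_\infty:=P\nu^2$ boundedly and pointwise in $I$. Since $\rho$ decreases on $(0,\frac12)$, formulas \eqref{e:phi} and \eqref{e:G} show that $\phi_0'$ and $G'$ are uniformly bounded. By dominated convergence they converge pointwise, and $\phi_0$ and $G$ converge uniformly. The limits satisfy
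\[
\phi_\infty'=-\frac\beta{3\nu}\Big(\cos\nu z-\cos\frac\nu2\Big),\qquad-G_\infty''=\phi_\infty'^2-\int\phi_\infty'^2,
\]
with $G_\infty'(\pm\frac12)=0$ and $\int G_\infty=0$. For both kinds of walls,
\[
G_\infty=\Big(\frac\beta{3\nu}\Big)^2\Big(\frac{\cos2\nu z}{8\nu^2}-\frac{2\cos(\nu/2)}{\nu^2}\cos\nu z\Big).
\]
The second term is absent for free walls, and is orthogonal to $\sin^2\nu z$ for rigid walls. Thus
\[
\Gamma_1\to\mu_\infty\int G_\infty\sin^2\nu z=-\frac{P\beta^2}{288\,\nu^2}<0 .
\]

(b) The coefficients and data in \eqref{e:Z} converge boundedly and in $L^2$. The limiting problem is uniquely solvable, because $\int\phi_\infty\sin\nu z<0$. Hence $Z$ converges to its solution $Z_\infty$. Write $Z_\infty=c\sin\nu z+Z^\perp$, where $\perp$ denotes the component orthogonal to $\sin\nu z$ in $L^2$. Since $\mu_\infty$ is constant,
\[
(-P\partial_z^2-\mu_\infty)Z^\perp=\mu_\infty\phi_\infty^\perp .
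\]
The operator on the left is nonnegative on odd functions, so $\int\phi_\infty Z^\perp\ge0$. The side condition reads
\[
\int\phi_\infty^2+\int\phi_\infty Z^\perp+c\int\phi_\infty\sin\nu z=0 .
\]
Therefore $c>0$, and $\ell\to c/2>0$.

(c) By \eqref{e:h} and Lemma~\ref{l:r}, $h\,dr/dN\le\max\phi_0'^2\lesssim1$. Also $\Gamma_2\le\frac12P\Lambda h\max V_0^2$, and both $\gamma$ and $\Lambda$ are $O(1/N)$. Hence
\[
\gamma\Gamma_2\lesssim\Big(N^2\frac{dr}{dN}\Big)^{-1}.
\]
By Lemma~\ref{l:r}, this tends to zero along some sequence $N\to\infty$.

By (a)--(c), $\lambda_2>0$ far enough along that sequence. This provides $N_+$.
\end{proof}

\section{Analysis of eigenvalues of the Boussinesq system}\label{s:full}

Take $N_\pm$ from Proposition~\ref{p:sign}. Fix $s>0$ so small that Propositions~\ref{p:tilt} and \ref{p:exp} apply on $[N_-,N_+]$, and that the eigenvalue found there, now called $\lambda^0(N)$, satisfies
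\begin{equation}\label{e:cross}
\im\lambda^0(N)>0,\qquad\re\lambda^0(N_-)<0<\re\lambda^0(N_+).
\end{equation}
This fixes the functions $r_1(N),r_2(N)$ and the equilibria $U_*=U_*(N)$. Below, $o(1)$ refers to norms as $\eps\to0$. It is uniform in $N$, and in $\lambda$ on compact sets, since the limiting objects depend continuously on these parameters.

\subsection{Transfer of operators}

For a bounded operator $\cK$ on $X_0$, put $\cK^\sharp=J^*\cK J$. Call $\cK$ {\em admissible} if its $A$, $C$ and $T$ components are compact operators.

\begin{lemma}\label{l:tr}
If $\cK$ is bounded and $\cG$ is admissible, then $\cK^\sharp\cG^\sharp=(\cK\cG)^\sharp+o(1)$. If $\cK$ is admissible, $(1+\cK)^{-1}=1+\cG$ exists, and $\cK_\eps=\cK^\sharp+o(1)$, then $1+\cK_\eps$ is invertible for small $\eps$, and its inverse is $1+\cG^\sharp+o(1)$.
\end{lemma}

\begin{proof}
Strong convergence is uniform on compact sets. So Lemma~\ref{l:JJ} gives $(JJ^*-1)\cG\to0$ in norm for admissible $\cG$, which proves the first claim. In the second, $\cG=-\cK(1+\cG)$ is admissible. By the first claim, both products of $1+\cK_\eps$ and $1+\cG^\sharp$ equal $1+o(1)$.
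\end{proof}

For $\eps\ge0$ define $M_\eps$ and $\cF_\eps$ by
\[
\fa_\eps(M_\eps W,\cdot)=\fm_\eps(W,\cdot),\qquad\fa_\eps(\cF_\eps(W),\cdot)=\fn_\eps(W,W,\cdot)-\sigma\fm_\eps(W,\cdot).
\]
By \eqref{e:weak}, equilibria are the solutions of $W+\cF_\eps(W)=0$. The linearization $\cL_\eps$ at an equilibrium $W_*$ has the resolvent
\begin{equation}\label{e:res}
(\lambda-\cL_\eps)^{-1}=\big(1+\cF_\eps'(W_*)+\lambda M_\eps\big)^{-1}M_\eps
\end{equation}
on $X$, or on $X_0$ if $\eps=0$. Lemma~\ref{l:forms} shows that, uniformly on bounded sets,
\begin{equation}\label{e:cmp}
M_\eps=M_0^\sharp+o(1),\quad\cF_\eps(W)=J^*\cF_0(JW)+o(1),\quad\cF_\eps'(W)=\cF_0'(JW)^\sharp+o(1),
\end{equation}
and that $\cF_\eps''$ is uniformly bounded.

The operator $M_0$ is compact. So is each term of $\cF_0'(U_*)$, except the one coming from $\tilde V'\im(\bar A_*A')$. That term depends only on $A$ and has only a $V$ component. Hence $\cF_0'(U_*)+\lambda M_0$ is admissible and has compact square. In particular, $1+\cF_0'(U_*)+\lambda M_0$ is invertible unless $\lambda$ is an eigenvalue of $\cL_0$.

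\subsection{Proof of Theorem~\ref{t:eig}}

By Lemma~\ref{l:JJ} and \eqref{e:cmp}, $J^*U_*+\cF_\eps(J^*U_*)=o(1)$. Zero is not an eigenvalue of $\cL_0$, so by Lemma~\ref{l:tr} the operator $1+\cF_\eps'(J^*U_*)$ has a uniformly bounded inverse. The contraction principle gives an equilibrium
\[
W_*(N)=J^*U_*(N)+o(1),
\]
unique in a ball of fixed radius about $J^*U_*(N)$. It is smooth, by the regularity theory for the Stokes and Laplace equations \cite{Te}. For fixed $\eps$ it is analytic in $N$, by the implicit function theorem and local uniqueness. Also $JW_*\to U_*$.

By Lemma~\ref{l:bound}, the eigenvalues of $\cL_\eps$ with $\re\lambda\ge0$ lie in a fixed bounded set. By \eqref{e:res}, \eqref{e:cmp} and Lemma~\ref{l:tr},
\[
(\lambda-\cL_\eps)^{-1}=\big((\lambda-\cL_0)^{-1}\big)^\sharp+o(1)
\]
on compact subsets of the resolvent set of $\cL_0$. Consider disks of a fixed small radius about $\lambda^0(N)$ and $\overline{\lambda^0(N)}$. For small $\eps$, the operator $\cL_\eps$ has no eigenvalue with $\re\lambda\ge0$ outside them.

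Integrating the resolvent around the first disk gives $\Pi_\eps=\Pi_0^\sharp+o(1)$ for the spectral projections. The rank of $\Pi_0^\sharp$ is at most one. If $\Pi_\eps$ had rank two or more, its range would contain a unit vector annihilated by $\Pi_0^\sharp$, which is impossible. On the other hand, let $e_0$ be a normalized eigenfunction of $\cL_0$ for $\lambda^0$. Then Lemma~\ref{l:JJ} gives
\[
J\Pi_\eps J^*e_0=JJ^*\Pi_0JJ^*e_0+o(1)\to e_0 .
\]
So $\Pi_\eps$ has rank one, and its range is spanned by a function with nonzero mean wind.

The disk therefore contains exactly one eigenvalue $\lambda(N)$. It is algebraically simple, and hence analytic in $N$. Since the radius can be taken arbitrarily small, $\lambda(N)\to\lambda^0(N)$ uniformly as $\eps\to0$. With \eqref{e:cross}, this proves the theorem. \qed

\subsection{Proof of Theorem~\ref{t:hopf}}

Hopf bifurcation without transversality is classical; see \cite{CMY,Ki}. We include the short argument needed here.

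Fix $R>R_0$. Since $\re\lambda$ is analytic, it has an isolated zero $N_*\in(N_-,N_+)$ at which it changes sign. Write $\lambda(N_*)=i\varpi_*$, and let $e(N)$ be an eigenfunction for $\lambda(N)$, analytic near $N_*$. We seek $W=W_*(N)+Y(\tau)$, where $\tau=\varpi t$ and $Y$ is $2\pi$-periodic. After eliminating the pressure, the equation is
\begin{equation}\label{e:Y}
(\varpi\partial_\tau-\cL_\eps)Y=Q(Y,Y),
\end{equation}
where $\cL_\eps$ and the advection term $Q$ depend analytically on $N$.

Let $\mathcal H$ be the closure of $X$ in $L^2$. Let $\mathcal H^2$ consist of the elements of $X\cap H^2$ that satisfy \eqref{e:BC}. Put
\[
\mathcal X=H^1(\mathbb T;\mathcal H)\cap L^2(\mathbb T;\mathcal H^2),\qquad\mathcal Y=L^2(\mathbb T;\mathcal H).
\]
Then $Q:\mathcal X\times\mathcal X\to\mathcal Y$ is bounded, because $\mathcal X\subset C(\mathbb T;H^1)$ and $\|\bv\cdot\nabla f\|\lesssim\|\bv\|_{H^1}\|f\|_{H^2}$. Let $\cP$ be the projection onto $\{\re(ce^{i\tau}e(N)):c\in\mathbb C\}$ obtained by applying $\Pi_\eps$ to the first Fourier coefficient. It commutes with $\varpi\partial_\tau-\cL_\eps$.

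At $N=N_*$, the number $in\varpi_*$ with $n\in\mathbb Z$ is an eigenvalue only for $n=\pm1$. Since $\cL_\eps$ is a lower-order perturbation of the Stokes and Laplace operators, its resolvent at $in\varpi_*$ is $O(1/|n|)$ for large $|n|$. By Fourier series, $(\varpi\partial_\tau-\cL_\eps)(1-\cP)+\cP$ is thus an isomorphism $\mathcal X\to\mathcal Y$ for $(N,\varpi)$ near $(N_*,\varpi_*)$. For small $a>0$, the equation
\[
(\varpi\partial_\tau-\cL_\eps)(1-\cP)Y+\cP Y=a\re(e^{i\tau}e(N))+(1-\cP)Q(Y,Y)
\]
therefore has a solution
\begin{equation}\label{e:Ysol}
Y=a\re(e^{i\tau}e(N))+O(a^2),
\end{equation}
continuous in $(N,\varpi)$. It solves \eqref{e:Y} exactly when the $\cP$ component of \eqref{e:Y} holds. After division by $a$, that condition is one complex equation,
\[
i\varpi-\lambda(N)+O(a)=0 .
\]

Choose a small rectangle about $(N_*,\varpi_*)$ such that $\re\lambda(N)$ has opposite signs on its two $N$-sides and $\varpi-\im\lambda(N)$ has opposite signs on its two $\varpi$-sides. For every small $a$, the Poincar\'e--Miranda theorem gives a solution $(N,\varpi)$ in this rectangle.

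We obtain a periodic strong solution of \eqref{e:S}, which is smooth by parabolic regularity. By \eqref{e:Ysol} and part 1 of Theorem~\ref{t:eig}, the first time harmonic of its mean wind is nonzero for small $a$. So the mean wind is not constant, and the least period is $2\pi/\varpi$, with $\varpi$ as close as we like to $\varpi_*\in[c_0,1/c_0]$. Undoing the scaling and using \eqref{e:k} completes the proof. \qed

\begin{thebibliography}{99}
\bibitem{BB} P.~J. Blennerhassett and A.~P. Bassom, {\em Nonlinear high-wavenumber B\'enard convection}, IMA J. Appl. Math., 52 (1994).
\bibitem{BI} B.~Braaksma and G.~Iooss, {\em Existence of bifurcating quasipatterns in steady B\'enard--Rayleigh convection}, Arch. Ration. Mech. Anal., 231 (2019).
\bibitem{Bu} F.~H. Busse, {\em The oscillatory instability of convection rolls in a low Prandtl number fluid}, J. Fluid Mech., 52 (1972).
\bibitem{CMY} S.-N. Chow, J.~Mallet-Paret, and J.~A. Yorke, {\em Global Hopf bifurcation from a multiple eigenvalue}, Nonlinear Anal., 2 (1978).
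\bibitem{CB} R.~M. Clever and F.~H. Busse, {\em Transition to time-dependent convection}, J. Fluid Mech., 65 (1974).
\bibitem{HI} M.~Haragus and G.~Iooss, {\em Bifurcation of symmetric domain walls for the B\'enard--Rayleigh convection problem}, Arch. Ration. Mech. Anal., 239 (2021).
\bibitem{HK} L.~N. Howard and R.~Krishnamurti, {\em Large-scale flow in turbulent convection: a mathematical model}, J. Fluid Mech., 170 (1986).
\bibitem{HMW} C.-H. Hsia, T.~Ma, and S.~Wang, {\em Stratified rotating Boussinesq equations in geophysical fluid dynamics: dynamic bifurcation and periodic solutions}, J. Math. Phys., 48 (2007).
\bibitem{HP} D.~W. Hughes and M.~R.~E. Proctor, {\em A low-order model of the shear instability of convection: chaos and the effect of noise}, Nonlinearity, 3 (1990).
\bibitem{Ka} T.~Kato, {\em Perturbation Theory for Linear Operators}, 2nd ed., Springer, 1976.
\bibitem{Ki} H.~Kielh\"ofer, {\em Bifurcation Theory}, 2nd ed., Springer, 2012.
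\bibitem{MRWP} P.~C. Matthews, A.~M. Rucklidge, N.~O. Weiss, and M.~R.~E. Proctor, {\em The three-dimensional development of the shearing instability of convection}, Phys. Fluids, 8 (1996).
\bibitem{Mi} A.~Mielke, {\em Mathematical analysis of sideband instabilities with application to Rayleigh--B\'enard convection}, J. Nonlinear Sci., 7 (1997).
\bibitem{PS} A.~Pellew and R.~V. Southwell, {\em On maintained convective motion in a fluid heated from below}, Proc. Roy. Soc. London A, 176 (1940).
\bibitem{Ra} P.~H. Rabinowitz, {\em Existence and nonuniqueness of rectangular solutions of the B\'enard problem}, Arch. Ration. Mech. Anal., 29 (1968).
\bibitem{RM} A.~M. Rucklidge and P.~C. Matthews, {\em Analysis of the shearing instability in nonlinear convection and magnetoconvection}, Nonlinearity, 9 (1996).
\bibitem{Te} R.~Temam, {\em Navier--Stokes Equations: Theory and Numerical Analysis}, AMS Chelsea, 2001.
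\bibitem{Va} S.~Vakulenko, {\em Strange attractors for Oberbeck--Boussinesq model}, J. Dynam. Differential Equations, 33 (2021).
\bibitem{WYNN} Y.~Watanabe, N.~Yamamoto, M.~T. Nakao, and T.~Nishida, {\em A numerical verification of nontrivial solutions for the heat convection problem}, J. Math. Fluid Mech., 6 (2004).
\bibitem{Yu} V.~I. Yudovich, {\em On the origin of convection}, J. Appl. Math. Mech., 30 (1966).
\end{thebibliography}

\end{document}
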